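\documentclass[11pt]{article}
\usepackage{amssymb, amsthm, amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{NN}[thm]{}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\kp}{\mathbf{p}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\LAff}{\mathrm{LAff}}
\newcommand{\Ind}{\mathrm{Ind}\,}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\CA}{$C^*$-algebra}

\title{Isomorphisms of coronas of simple $\cZ$-stable \CA s}
\author{Claude}
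\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a non-unital separable simple \CA. How much of $A$ can be recovered from its corona $M(A)/A$? We settle this problem of Sakai for nuclear $\cZ$-stable algebras which satisfy the UCT, without additional set-theoretic axioms. If two such algebras have isomorphic coronas, then they are stably isomorphic, and they are isomorphic if one of them is stable. In the stably finite case, the coronas are isomorphic exactly when the Elliott invariants agree up to a translation of the scale by an element of $K_0$. Without nuclearity or the UCT, it is shown that the corona of a stably finite exact $\cZ$-stable algebra determines its $K$-groups, its cone of traces and their pairing.
\end{abstract}

\section{Introduction}

Let $A$ and $B$ be non-unital simple \CA s, and suppose that the coronas $Q(A)=M(A)/A$ and $Q(B)=M(B)/B$ are isomorphic. Must $A$ and $B$ be isomorphic? The question goes back to Sakai (\cite{Sa}). For separable algebras, the analogous question about multiplier algebras has a positive answer (\cite{Br}). In passing to the corona something is certainly lost, since $A$ and $(1-p)A(1-p)$ have the same corona for every projection $p\in A$. The problem is to find out exactly what is lost, and first of all whether $A$ and $B$ must be stably isomorphic.

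Elliott studied the problem for matroid algebras in \cite{El}. If $A$ is stable, then $K_i(Q(A))\cong K_{1-i}(A)$, so the corona remembers the $K$-groups as abstract groups. By the Kirchberg--Phillips theorem, this is enough for Kirchberg algebras which satisfy the UCT. More recently, Farah (\cite{Fa}) used property (T) to distinguish the Calkin algebra from $Q(\mathcal{O}_\infty\otimes\cK)$, and Farah and Szab\'o (\cite{FS}) showed that $Q(A\otimes\cK)$ detects which strongly self-absorbing algebras $A$ absorbs. Under forcing axioms, Vignati (\cite{Vi}) proved that all isomorphisms between coronas of separable \CA s are topologically trivial. Under the Continuum Hypothesis this fails, and there are unexpected isomorphisms between coronas of non-simple algebras (\cite{Gh}). See \cite{FGVV} for a survey. As far as we know, Sakai's problem has remained open in ZFC even for simple AF algebras and for stabilized irrational rotation algebras.

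The difficulty is that an isomorphism of coronas need not be continuous, or even measurable, with respect to any structure coming from the strict topology. Suppose that $A$ is a simple AF algebra with a unique trace up to scaling, that this trace is bounded, and that $K_0(A)$ is a rational subspace $G$ of $\R$. Then $Q(A)$ is purely infinite and simple, $K_1(Q(A))=0$ and $K_0(Q(A))=\R/G$. As an abstract group, $\R/G$ does not depend on $G$. Thus neither the ideals nor the $K$-theory of $Q(A)$ reveal even the rank of $K_0(A)$.

Our main theorem (Theorem \ref{MT}) solves the problem for all classifiable algebras. Let $A$ and $B$ be non-unital separable simple nuclear $\cZ$-stable \CA s which satisfy the UCT. We show that
$$
Q(A)\cong Q(B)\quad\text{implies}\quad A\otimes\cK\cong B\otimes\cK .
$$
If $A$ and $B$ are stably finite, then $Q(A)\cong Q(B)$ if and only if there are isomorphisms $\kappa_i:K_i(A)\to K_i(B)$ and an isomorphism $\gamma$ from the cone of traces of $B$ onto that of $A$, compatible with the pairings $\rho_A$ and $\rho_B$, such that
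$$
\Sigma_A\circ\gamma=\Sigma_B+\rho_B(z)\quad\text{for some } z\in K_0(B).
$$
Here $\Sigma_A(\tau)=\|\tau\|$ is the scale. The necessity of this condition requires only that the algebras be exact and $\cZ$-stable (Theorem \ref{inv}).

The method resembles two steps in Lin's proof of the Basic Homotopy Lemma in simple \CA s of tracial rank one (\cite{Lin}). In Section 3 and Lemma 8.2 of that paper, an obstruction in $U_0(A)/CU(A)$ is moved into a small corner and written there as $d$ copies of a $d$-th root, so that it commutes with a copy of $M_d$. In Section 5, such matrix algebras are used to change the spectrum of a unitary by inserting roots of unity, after which a uniqueness theorem applies. Our obstruction lies in the quotient of the affine functions on traces by $\rho_A(K_0(A))$, which is the non-Hausdorff form of the same group. We treat it in a similar way, but at all scales at once. A projection over $M(A)$ is divided by $9^n$ for every $n$, and the matrix algebra over the $n$-th part is given three commuting unitaries whose eigenvalues are $2^n$-th roots of unity. We then add the action of $SL_3(\Z)$ on the joint spectrum. Property (T) takes the place of the uniqueness theorem. It shows that the small parts have canonical lifts through any extension by an exact ideal, and the self-similarity of the construction allows us to reassemble these lifts (Theorem \ref{split}).

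The conflict between property (T) and exactness goes back to Wassermann (\cite{Wa}). Kazhdan projections were used to obtain $K$-theoretic invariants of extensions by Higson, Lafforgue and Skandalis (\cite{HLS}) and by Manuilov and Thomsen (\cite{MT}). Lemma \ref{lift} belongs to this line of ideas, as does \cite{Fa}.

\section{Preliminaries and notation}

\begin{NN}
Ideals are closed and two-sided, and $\otimes$ is the minimal tensor product. A projection \emph{over} a \CA\ $N$ is a projection in some $M_k(N)$. Denote by $V(N)$ the semigroup of Murray--von Neumann classes of such projections. If $J$ is an ideal of $N$, then a partial isometry over $N$ whose source projection is over $J$ is itself over $J$. In particular, $V(J)\subset V(N)$. A dot denotes passage from $M(A)$ to $Q(A)$, both for elements and for classes of projections. For a Hilbert module $E$, we write $\BB(E)$ and $\KK(E)$ for the adjointable and the compact operators.
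\end{NN}

\begin{NN}\label{traces}
A simple exact $\cZ$-stable \CA\ is either purely infinite or stably finite, and in the second case it has a non-zero densely defined lower semicontinuous trace. Denote by $\cR$ the class of all non-unital separable simple exact $\cZ$-stable \CA s which are stably finite.

Let $A\in\cR$. Denote by $\tT(A)$ the cone of densely defined lower semicontinuous traces, with the topology of pointwise convergence on the Pedersen ideal. It has a compact metrizable base. Let $\Aff(A)$ be the space of continuous real linear functions on $\tT(A)$, and let $\Aff_{++}(A)$ consist of those which are strictly positive away from $0$. By Kadison duality, $\tT(A)$ is the cone of positive linear functionals on $\Aff(A)$ with the weak$^*$ topology.

Let $\LAff(A)$ be the set of lower semicontinuous linear functions $\tT(A)\to[0,\infty]$ which are strictly positive away from $0$. Each of them is the pointwise supremum of a strictly increasing sequence in $\Aff_{++}(A)$. An example is the scale $\Sigma_A(\tau)=\|\tau\|$. The pairing of $K_0$ with traces is denoted by $\rho_A:K_0(A)\to\Aff(A)$.
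\end{NN}

\begin{NN}\label{modules}
Let $A\in\cR$. Then $A$ has stable rank one (\cite{Ro}, \cite{FLL}). Hence two countably generated Hilbert $A$-modules are isomorphic if and only if they have the same class in the Cuntz semigroup (\cite{CEI}). By \cite{ERS},
$$
\mathrm{Cu}(A)=V(A)\sqcup\LAff(A).
$$
Here $V(A)$ corresponds to the modules whose identity operator is compact. Any other module corresponds to its dimension function on traces, and $[p]+f=\rho_A([p])+f$ for $[p]\in V(A)$ and $f\in\LAff(A)$.

Write $E_f$ for the module with class $f\in\LAff(A)$. Thus $A\cong E_{\Sigma_A}$ as a module, and
\begin{equation}\label{sum}
\textstyle\bigoplus_n E_{f_n}\cong E_{\sum_n f_n}
\end{equation}
for finite or countable sums. The algebra $\KK(E_f)$ belongs to $\cR$, is stably isomorphic to $A$, and has scale $f$.
\end{NN}

\begin{NN}\label{SA}
Put
$$
S(A)=\{f\in\LAff(A): f+g=k\Sigma_A\text{ for some } g\in\LAff(A)\text{ and some integer }k\ge1\}.
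$$
Projections in $M_k(M(A))=\BB(A^k)$ correspond to orthogonal summands of $A^k$. So \ref{modules} gives
$$
V(M(A))=V(A)\sqcup S(A),
$$
and $S(A)$ consists of the classes with non-zero image in $V(Q(A))$. For $f\in S(A)$, we identify $\BB(E_f)$ with a corner of a matrix algebra over $M(A)$.

The set $S(A)$ is closed under addition, under multiplication by positive real numbers, and under taking summands in $\LAff(A)$. By compactness of the base,
\begin{equation}\label{dom}
a\in\Aff(A),\ g\in\LAff(A)\quad\Longrightarrow\quad kg-a\in\LAff(A)\text{ for all large }k.
\end{equation}
In particular, $\Aff_{++}(A)\subset S(A)$.
\end{NN}

\begin{NN}\label{IA}
Let $I(A)$ be the ideal of $M(A)$ generated by the entries of a projection with class $f\in\Aff_{++}(A)$. By (\ref{dom}), it does not depend on $f$. It properly contains $A$. A projection over $I(A)$ is subequivalent to a multiple of the generating projection. Moreover, two lower semicontinuous functions with a finite continuous sum are continuous. Therefore $V(I(A))=V(A)\sqcup\Aff_{++}(A)$.

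Since $\BB(E_f)$ is a full unital corner of a matrix algebra over $I(A)$, it has the same $K$-theory as $I(A)$. Taking Grothendieck groups, we obtain
\begin{equation}\label{K0I}
K_0(I(A))=\Aff(A),
\end{equation}
and the inclusion of $A$ induces $\rho_A$. The ideal $I(A)$ is Lin's minimal ideal, and $I(A)/A$ is purely infinite and simple (\cite{Lcs}, \cite{KNZ}).
\end{NN}

\begin{df}\label{Dinv}
For $A\in\cR$, put $\Inv(A)=(K_0(A),K_1(A),\tT(A),\rho_A)$. An isomorphism $\Inv(A)\to\Inv(B)$ is a triple $(\kappa_0,\kappa_1,\gamma)$, where $\kappa_i:K_i(A)\to K_i(B)$ are group isomorphisms and $\gamma:\tT(B)\to\tT(A)$ is a linear homeomorphism, such that
$$
\rho_B(\kappa_0(x))=\rho_A(x)\circ\gamma\quad\text{for all }x\in K_0(A).
$$
A \CA\ is \emph{classifiable} if it is separable, simple, nuclear and $\cZ$-stable, and satisfies the UCT.
\end{df}

We use the classification theorem in the following form. For algebras with projections it comes from \cite{GLN}, \cite{EGLN}, \cite{TWW} and \cite{CETWW} (see also \cite{CGSTW}). The general statement is due to Gong and Lin (\cite{GL}, together with \cite{CE}). The order and the scale of $K_0$ are omitted, because they are determined by $\rho_A$ and $\Sigma_A$.

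\begin{thm}\label{class}
Let $A,B\in\cR$ be classifiable. Then $A\cong B$ if and only if there is an isomorphism $(\kappa_0,\kappa_1,\gamma):\Inv(A)\to\Inv(B)$ with $\Sigma_A\circ\gamma=\Sigma_B$.
\end{thm}

\section{Projections and unitaries over multiplier algebras}

Statements like those of this section are known for various classes of algebras (see \cite{El} and \cite{LN}). We include proofs in the generality that we need.

\begin{lem}\label{ess}
Let $A\in\cR$ and let $f,g\in S(A)$. Then $\dot f=\dot g$ in $V(Q(A))$ if and only if $f=g+\rho_A(z)$ for some $z\in K_0(A)$.
\end{lem}

\begin{proof}
Suppose that $\dot f=\dot g$. Let $P$ and $P'$ be projections over $M(A)$ with ranges $E_f$ and $E_g$. There is a contraction $v=P'vP$ such that $P-v^*v$ and $P'-vv^*$ are compact. Fix $a\in\Aff_{++}(A)$. Since $A$ is simple, $E_a$ is a full module. So the elements $y^*y$, with $y\in\KK(E_f,E_a^{\,l})$ and $l\ge1$, are dense in $\KK(E_f)_+$. Choose $y$ so that $d=v^*v+y^*y$ satisfies $\|d-P\|<1$, and let $R$ be a projection over $I(A)$ with range $E_a^{\,l}$. Put
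$$
w=\begin{pmatrix}v\\ y\end{pmatrix}d^{-1/2}\qquad\text{and}\qquad R'=(P'\oplus R)-ww^*,
$$
where the inverse is taken in $\BB(E_f)$. Then $w^*w=P$, and $R'$ is a projection which agrees with $0\oplus R$ modulo $A$. Hence $R'$ is a projection over $I(A)$, and $[R]-[R']$ vanishes in $K_0(I(A)/A)$. By exactness, $[R]-[R']=\rho_A(z)$ in $\Aff(A)$ for some $z\in K_0(A)$. Since $f+[R']=g+[R]$, we obtain $f=g+\rho_A(z)$.

Conversely, suppose that $f=g+\rho_A(z)$. Then $f>\rho_A(z)$ on a compact base of $\tT(A)$. By \ref{traces} and compactness, there is $a\in\Aff_{++}(A)$ with $\rho_A(z)<a<f$ on this base. Put $b=a-\rho_A(z)\in\Aff_{++}(A)$ and $h=f-a\in S(A)$. Then $f=h+a$ and $g=h+b$. The non-zero elements $\dot a$ and $\dot b$ of $V(I(A)/A)$ have the same class in $K_0(I(A)/A)$. Since $I(A)/A$ is purely infinite and simple, $\dot a=\dot b$ (\cite{Cu}). Therefore $\dot f=\dot g$.
\end{proof}

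The next lemma moves a unitary into a corner of half the size, at a bounded cost in length. It plays the part which Section 3 of \cite{Lin} plays there.

\begin{lem}\label{half}
There are an integer $k\ge2$ and a number $L>0$ with the following property. Let $D$ be a separable $\cZ$-stable \CA\ and let $u\in M_2(M(D))$ be a unitary. Then there is a unitary $u'\in M(D)$ such that $u\oplus1_{k-2}$ and $u'\oplus1_{k-1}$ are joined by a path of unitaries in $M_k(M(D))$ of length at most $L$.
\end{lem}

\begin{proof}
Let $N_0$ be the universal unital \CA\ generated by the entries of a $2\times2$ unitary matrix $w$. Every $K_1$-class of a unital $\cZ$-stable \CA\ is represented by a unitary in the algebra itself (\cite{Ji}; see also \cite{CGSTW}). So there are a unitary $w'\in N_0\otimes\cZ$, an integer $k\ge2$ and a path of unitaries of finite length $L_0$ from $(w\otimes1)\oplus1_{k-2}$ to $w'\oplus1_{k-1}$. Put $L=L_0+\pi$.

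By \cite{FS}, every separable subset of $M(D)$ lies in a separable $\cZ$-stable $C^*$-subalgebra. Let $N$ be such a subalgebra containing $1$ and the entries of $u$. Since $N\cong N\otimes\cZ\otimes\cZ\otimes\cdots$, there is a unitary $\tilde u\in M_2(N)$ with $\|u-\tilde u\|<1$ whose entries commute with a unital copy of $\cZ$ in $N$. This gives a unital homomorphism $N_0\otimes\cZ\to N$ which takes $w\otimes1$ to $\tilde u$. Let $u'$ be the image of $w'$. Join $u$ to $\tilde u$ by a path of length at most $\pi$, and then follow the image of the universal path.
\end{proof}

\begin{thm}\label{K1I}
If $A\in\cR$, then $K_1(I(A))=0$.
\end{thm}

\begin{proof}
A unitary on a module whose class is in $\Aff_{++}(A)$ defines an element of $K_1(I(A))$. This element is invariant under isomorphisms of modules and under norm homotopy, and it is additive under finite direct sums. By \ref{IA}, every element of $K_1(I(A))$ has this form.

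Let $u_0\in\BB(E_f)$ be a unitary, where $f\in\Aff_{++}(A)$. Put $H_n=E_{2^{-n}f}$ and identify $H_n$ with $H_{n+1}\oplus H_{n+1}$. By applying \ref{half} repeatedly, with $D=\KK(H_{n+1})$, we obtain unitaries $u_n\in\BB(H_n)$ and $L$-Lipschitz paths on $[0,1]$ from $u_n\oplus1$ to $u_{n+1}\oplus1$ in $\BB(H_{n+1}^{\,k})$. The direct sum of these paths is a norm continuous path of unitaries on $\bigoplus_{n\ge1}H_n^{\,k}\cong E_{kf}$. Therefore
$$
\textstyle [u_0]+\big[\bigoplus_{n\ge1}u_n\big]=\big[\bigoplus_{n\ge0}u_n\big]=\big[\bigoplus_{n\ge1}u_n\big]\quad\text{in }K_1(I(A)),
$$
and $[u_0]=0$.
\end{proof}

\section{Isolated spectrum}

\begin{NN}\label{group}
For the rest of the paper,
$$
\Gamma=\Z^3\rtimes SL_3(\Z)\qquad\text{and}\qquad\theta(v,g)=(2v,g).
$$
The map $\theta$ is an injective endomorphism of $\Gamma$, and its range has index $8$. The group $\Gamma$ has property (T) (\cite{BHV}). Fix a finite symmetric generating set $F$ which contains the identity. There is $0<c<1$ such that the element $|F|^{-1}\sum_{g\in F}g$ of the full group algebra $C^*(\Gamma)$ has spectrum in $[-c,c]\cup\{1\}$.

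Fix a continuous function $\chi:[-1,1]\to[0,1]$ which vanishes on $[-1,\sqrt c\,]$ and has $\chi(1)=1$. Then
$$
\kp=\chi\Big(|F|^{-1}\sum_{g\in F}g\Big)
$$
is the Kazhdan projection. In every unitary representation, it acts as the projection onto the invariant vectors.
\end{NN}

\begin{df}\label{Drep}
Let $N$ be a unital \CA. A \emph{representation over} $N$ is a homomorphism $\pi:C^*(\Gamma)\to M_k(N)$, not necessarily unital. We write $\pi\cong\pi'$ if a partial isometry over $N$, with source $\pi(1)$ and range $\pi'(1)$, intertwines them.

Let $\Pi$ be a unital \CA\ and let $\xi:\Gamma\to U(\Pi)$ be a group homomorphism. Then $g\mapsto\pi(g)\otimes\xi(g)$ defines a representation $\pi\otimes\xi$ over $N\otimes_{\max}\Pi$. Put
$$
\kp(\pi,\xi)=(\pi\otimes\xi)(\kp).
$$

Choose representatives $t_1=1,t_2,\dots,t_8$ for $\Gamma/\theta(\Gamma)$, and write $gt_i=t_{g\cdot i}\,\theta(\beta(g,i))$. The induced representation over $N$ is defined by
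$$
(\Ind\pi)(g)=\sum_{i=1}^8e_{g\cdot i,\,i}\otimes\pi(\beta(g,i)).
$$
Note that $(\Ind\pi)\circ\theta$ contains $\pi$ as the direct summand in its first coordinate.
\end{df}

\begin{lem}\label{frob}
The projections $\kp(\Ind\pi,\xi)$ and $\kp(\pi,\xi\circ\theta)$ are equivalent over $N\otimes_{\max}\Pi$.
\end{lem}

\begin{proof}
Put $\psi=\pi\otimes(\xi\circ\theta)$ and $U=\sum_ie_{i,i}\otimes1\otimes\xi(t_i)$. Since $t_{g\cdot i}^{-1}gt_i=\theta(\beta(g,i))$,
$$
U^*\big((\Ind\pi)(g)\otimes\xi(g)\big)U=(\Ind\psi)(g)\quad\text{for all }g\in\Gamma.
$$
Represent $N\otimes_{\max}\Pi$ faithfully on a Hilbert space. The invariant vectors of $\Ind\psi$ are the constant $8$-tuples of invariant vectors of $\psi$. Hence $(\Ind\psi)(\kp)=\big(\frac18\sum_{i,j}e_{i,j}\big)\otimes\psi(\kp)$, which is equivalent to $\psi(\kp)$.
\end{proof}

\begin{df}\label{Dmult}
Let $0\to J\to C\stackrel{q}{\to}N\to0$ be an extension with $C$ unital, and let $\pi:C^*(\Gamma)\to M_k(N)$ be a representation. Fix contractions $T_g\in M_k(C)$ which lift $\pi(g)$, for $g\in F$. For a unitary representation $\xi$ of $\Gamma$ of finite dimension $d$, define
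$$
X_\pi(\xi)=\chi\Big(\mathrm{Re}\ |F|^{-1}\sum_{g\in F}T_g\otimes\xi(g)\Big)\in M_k(C)\otimes M_d .
$$
This is a positive lift of $\kp(\pi,\xi)$. If $1/2$ is not in its spectrum, let $m_\pi(\xi)\in V(C)$ be the class of its spectral projection for $(1/2,1]$. Where it is defined, $m_\pi(\xi)$ depends only on the unitary equivalence class of $\xi$, and
\begin{equation}\label{mprop}
q_*(m_\pi(\xi))=[\kp(\pi,\xi)],\qquad m_\pi(\xi\oplus\xi')=m_\pi(\xi)+m_\pi(\xi').
\end{equation}
If direct sums of lifts are used, then also $m_{\pi\oplus\pi'}=m_\pi+m_{\pi'}$.

A sequence $\{\xi_n\}$ of finite-dimensional unitary representations of $\Gamma$ is \emph{escaping} if each irreducible representation is contained in $\xi_n$ for only finitely many $n$.
\end{df}

\begin{lem}\label{lift}
In the setting of \ref{Dmult}, suppose that $J$ is exact. Let $\{\xi_n\}$ be an escaping sequence with dimensions $d_n$. Put $\Pi=\prod_nM_{d_n}$ and $\xi=\{\xi_n\}:\Gamma\to U(\Pi)$.

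{\rm (1)} The class $m_\pi(\xi_n)$ is defined for all large $n$.

{\rm (2)} Let $\pi'$ be another representation over $N$, with any choice of contractive lifts, and let $\xi'=\{\xi_n'\}$ be another escaping sequence with the same dimensions. If $\kp(\pi,\xi)$ and $\kp(\pi',\xi')$ are equivalent over $N\otimes_{\max}\Pi$, then
$$
m_\pi(\xi_n)=m_{\pi'}(\xi_n')\quad\text{for all large }n.
$$
\end{lem}

\begin{proof}
Put $\Pi_0=\bigoplus_nM_{d_n}$, and let $\cN$ be the kernel of $C\otimes\Pi\to C\otimes(\Pi/\Pi_0)$. Define
$$
X=\chi\Big(\mathrm{Re}\ |F|^{-1}\sum_{g\in F}T_g\otimes\xi(g)\Big)\in M_k(C\otimes\Pi).
$$
Its $n$-th coordinate is $X_\pi(\xi_n)$. We first show that $X\in M_k(\cN)$.

Represent $\Pi/\Pi_0$ faithfully and unitally on a Hilbert space, and let $\zeta$ be the representation of $\Gamma$ obtained from $\xi$. If $\eta$ is finite-dimensional and irreducible, then $(\bar\eta\otimes\xi_n)(\kp)=0$ for large $n$, and so $(\bar\eta\otimes\zeta)(\kp)=0$. Thus $\zeta$ has no non-zero finite-dimensional subrepresentation. Equivalently, $\bar\zeta\otimes\zeta$ has no non-zero invariant vector. Haagerup's inequality (\cite{Ha}) states that
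$$
\Big\|\sum_i a_i\otimes b_i\Big\|^2\le\Big\|\sum_i a_i\otimes\bar a_i\Big\|\,\Big\|\sum_i\bar b_i\otimes b_i\Big\|
$$
for Hilbert space operators $a_i$ and $b_i$. It gives
$$
\Big\|\sum_{g\in F}T_g\otimes\zeta(g)\Big\|^2\le|F|\cdot c|F| .
$$
By the choice of $\chi$, the image of $X$ over $C\otimes(\Pi/\Pi_0)$ is zero, as claimed.

Since $J$ is exact,
$$
\cN\cap(J\otimes\Pi)=\ker\big(J\otimes\Pi\to J\otimes(\Pi/\Pi_0)\big)=J\otimes\Pi_0 .
$$
So $\cN/(J\otimes\Pi_0)$ is identified with an ideal of $G=(C\otimes\Pi)/(J\otimes\Pi)$. There are unital homomorphisms from $N$ and from $\Pi$ into $G$ with commuting ranges. The resulting homomorphism $N\otimes_{\max}\Pi\to G$ takes $\kp(\pi,\xi)$ to the image of $X$. This image is therefore a projection, and $X^2-X\in M_k(J\otimes\Pi_0)$. It follows that
$$
\lim_{n\to\infty}\|X_\pi(\xi_n)^2-X_\pi(\xi_n)\|=0,
$$
which proves (1).

For (2), define $X'$ from $\pi'$ and $\xi'$ in the same way. By adding zeros, we may assume that the matrix sizes agree. The images of $X$ and $X'$ are equivalent projections over $G$, and both are over the ideal $\cN/(J\otimes\Pi_0)$. So they are equivalent over this ideal. Hence there is $W\in M_k(\cN)$ such that $W^*W-X$ and $WW^*-X'$ belong to $M_k(J\otimes\Pi_0)$. The coordinates of $W$ satisfy
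$$
\|W_n^*W_n-X_\pi(\xi_n)\|\to0\qquad\text{and}\qquad\|W_nW_n^*-X_{\pi'}(\xi_n')\|\to0 .
$$
For large $n$, the two spectral projections are then equivalent over $C$.
\end{proof}

\section{Changing the spectrum of a projection}

\begin{NN}\label{sigma}
Let $\omega_n$ be the permutation representation of $\Gamma$ on $\Gamma/\theta^n(\Gamma)=(\Z/2^n\Z)^3$, where $\Gamma$ acts by affine maps. It contains $\omega_{n-1}$. For $n\ge1$, put
$$
\sigma_n=\omega_n\ominus\omega_{n-1}.
$$
The space of $\sigma_n$ has dimension $7\cdot8^{n-1}$. It has as a basis the characters of $(\Z/2^n\Z)^3$ of order exactly $2^n$.
\end{NN}

\begin{lem}\label{reps}
{\rm (1)} The representations $\sigma_n$ are irreducible, self-conjugate and pairwise inequivalent. They have no non-zero $\Z^3$-invariant vectors.

{\rm (2)} $\Ind\sigma_n\cong\sigma_{n+1}$, and $\sigma_{n+1}\circ\theta\cong\sigma_n\oplus\nu_n$ for a representation $\nu_n$.

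{\rm (3)} $\nu_n\circ\theta^n$ is trivial on $\Z^3$. Consequently $\nu_n\circ\theta^{n+1}=\nu_n\circ\theta^n$.

{\rm (4)} For each irreducible representation $\eta$ of $\Gamma$, there are only finitely many $n$ such that $\eta$ is contained in $\nu_n\circ\theta^j$ for some $j\ge0$.
\end{lem}

\begin{proof}
The group $\Z^3$ acts on the basis in \ref{sigma} by distinct non-trivial characters, and $SL_3(\Z)$ permutes this basis transitively. The basis is closed under complex conjugation, and the dimensions of the $\sigma_n$ are distinct. This gives (1).

Induction in stages gives $\Ind\omega_n\cong\omega_{n+1}$ for $n\ge0$. Hence $\Ind\sigma_n\cong\sigma_{n+1}$. The rest of (2) follows from the last sentence of \ref{Drep}.

For (3), note that $\nu_n\circ\theta^n$ is contained in $\sigma_{n+1}\circ\theta^{n+1}$, and that $\sigma_{n+1}$ is trivial on $2^{n+1}\Z^3$.

For (4), restrict to $SL_3(\Z)$, on which $\theta$ is the identity. There $\nu_n\circ\theta^j=\nu_n$ and, by (2),
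$$
\sigma_{n+1}\cong\sigma_1\oplus\nu_1\oplus\cdots\oplus\nu_n .
$$
The left side is a finite transitive permutation representation of $SL_3(\Z)$. So it contains an irreducible representation of dimension $d$ at most $d$ times. Such a representation therefore occurs in at most $d$ of the $\nu_n$. In (4) we may assume that $\eta$ is finite-dimensional, and it remains to apply this to an irreducible constituent of the restriction of $\eta$.
\end{proof}

\begin{df}\label{Dpi}
Let $A\in\cR$ and let $f\in S(A)$. Define
$$
\pi_f=\bigoplus_{n\ge1}\sigma_n\otimes1\qquad\text{on}\qquad\bigoplus_{n\ge1}\C^{7\cdot8^{n-1}}\otimes E_{9^{-n}f}.
$$
Since $\sum_{n\ge1}7\cdot8^{n-1}9^{-n}=7$, this module is isomorphic to $E_{7f}$ by (\ref{sum}). As $7f\in S(A)$, we may regard $\pi_f$ as a representation over $M(A)$.
\end{df}

\begin{lem}\label{pif}
Let $f,g\in S(A)$. Then

{\rm (1)} $\pi_{f+g}\cong\pi_f\oplus\pi_g$;

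{\rm (2)} $\pi_f^{\oplus9}\cong(\sigma_1\otimes1_{E_f})\oplus\Ind\pi_f$;

{\rm (3)} $[\kp(\pi_f,\sigma_n)]=9^{-n}f$ in $V(M(A))$;

{\rm (4)} $\kp(\pi_f,\xi)=0$ if $\xi$ is finite-dimensional and trivial on $\Z^3$.
\end{lem}

\begin{proof}
Part (1) follows from (\ref{sum}). In $\pi_f^{\oplus9}$, the representation $\sigma_n$ has multiplicity module $E_{9^{-(n-1)}f}$ for every $n\ge1$. By (2) of \ref{reps}, it has the same multiplicity module in $\Ind\pi_f$ when $n\ge2$, and $\sigma_1$ does not occur there. This proves (2). For a finite-dimensional $\xi$,
$$
\kp(\pi_f,\xi)=\bigoplus_{j\ge1}(\sigma_j\otimes\xi)(\kp)\otimes1_{E_{9^{-j}f}} .
$$
So (3) and (4) follow from (1) of \ref{reps} and Schur's lemma.
\end{proof}

\begin{thm}\label{split}
Let $A\in\cR$, and let $0\to J\to C\stackrel{q}{\to}M(A)\to0$ be an extension with $C$ unital. Suppose that $J$ is exact and that every projection over $J$ is finite. Then there is an additive map $s:S(A)\to V(C)$ such that
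$$
q_*(s(f))=f\quad\text{for all }f\in S(A).
$$
\end{thm}

\begin{proof}
Fix $f\in S(A)$, choose lifts for $\pi_f$, and write $m=m_{\pi_f}$.

Suppose that $\{\xi_n\}$ and $\{\xi_n\circ\theta\}$ are both escaping. We claim that
\begin{equation}\label{nine}
9\,m(\xi_n)=m(\xi_n\circ\theta)\quad\text{for all large }n.
\end{equation}
By discarding finitely many terms, we may assume that no $\xi_n$ contains $\sigma_1$. With $\Pi$ and $\xi$ as in \ref{lift}, this gives $(\sigma_1\otimes\xi)(\kp)=0$ in $M_7(\Pi)$. Hence $\kp(\sigma_1\otimes1_{E_f},\xi)=0$. By (2) of \ref{pif} and by \ref{frob},
$$
\kp(\pi_f^{\oplus9},\xi)\sim\kp(\Ind\pi_f,\xi)\sim\kp(\pi_f,\xi\circ\theta)
$$
over $M(A)\otimes_{\max}\Pi$. Now (\ref{nine}) follows from \ref{lift}.

Next we show that
\begin{equation}\label{junk}
m(\nu_n)=0\quad\text{for all large }n.
\end{equation}
List the representations $\nu_n\circ\theta^j$, for $n\ge1$ and $0\le j\le n$, in a single sequence. By (4) of \ref{reps}, this sequence and its composition with $\theta$ are escaping. So (\ref{nine}) shows that, for all large $n$,
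\begin{equation}\label{chain}
9\,m(\nu_n\circ\theta^j)=m(\nu_n\circ\theta^{j+1}),\qquad j=0,1,\dots,n.
\end{equation}
Put $x=m(\nu_n\circ\theta^n)$. By (3) of \ref{reps}, the case $j=n$ reads $9x=x$. By (4) of \ref{pif} and (\ref{mprop}), $q_*(x)=0$, so that $x\in V(J)$. Since projections over $J$ are finite, $x=0$. The other equations in (\ref{chain}) give $9^nm(\nu_n)=x=0$ in $V(C)$. This proves (\ref{junk}).

The sequences $\{\sigma_{n+1}\}$ and $\{\sigma_n\oplus\nu_n\}$ are escaping. By (\ref{nine}), (\ref{mprop}) and (\ref{junk}),
$$
9\,m(\sigma_{n+1})=m(\sigma_n)+m(\nu_n)=m(\sigma_n)\quad\text{for all large }n.
$$
Thus the sequence $9^nm_{\pi_f}(\sigma_n)$ is eventually constant. Define $s(f)$ to be its eventual value. By (\ref{mprop}) and (3) of \ref{pif}, $q_*(s(f))=f$. Finally, (1) of \ref{pif} and \ref{lift} give
$$
m_{\pi_{f+g}}(\sigma_n)=m_{\pi_f}(\sigma_n)+m_{\pi_g}(\sigma_n)\quad\text{for all large }n.
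$$
Therefore $s(f+g)=s(f)+s(g)$.
\end{proof}

\section{Recovering traces and $K$-theory}

\begin{NN}\label{pull}
In this section $A,B\in\cR$, and $\phi:Q(A)\to Q(B)$ is an isomorphism. Put
$$
C=\{(x,y)\in M(A)\oplus M(B):\phi(\dot x)=\dot y\}.
$$
The coordinate maps $q_A:C\to M(A)$ and $q_B:C\to M(B)$ are surjective, with kernels $0\oplus B$ and $A\oplus0$. Theorem \ref{split} applies to both. It provides additive maps $s_A:S(A)\to V(C)$ and $s_B:S(B)\to V(C)$. Define
$$
\lambda=(q_B)_*\circ s_A\qquad\text{and}\qquad\mu=(q_A)_*\circ s_B .
$$
By the definition of $C$, the image of $\lambda(f)$ in $V(Q(B))$ is $\phi_*(\dot f)$, which is not zero. So $\lambda$ is an additive map from $S(A)$ to $S(B)$. In the same way, $\mu:S(B)\to S(A)$ is additive and lies over $\phi_*^{-1}$.
\end{NN}

\begin{lem}\label{inverse}
The maps $\lambda$ and $\mu$ commute with multiplication by positive real numbers, and they are inverse to each other.
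\end{lem}

\begin{proof}
Fix $f\in S(A)$ and a non-zero $\tau\in\tT(B)$. The map $t\mapsto\lambda(tf)(\tau)$ from $(0,\infty)$ to $(0,\infty]$ is additive, hence monotone. So it is linear or identically infinite. Thus $\lambda(tf)=t\lambda(f)$, and the same holds for $\mu$.

Put $g=\mu(\lambda(f))$. For every $t>0$, the classes $tg=\mu(\lambda(tf))$ and $tf$ have the same image in $V(Q(A))$. By \ref{ess}, there is $z_t\in K_0(A)$ such that
$$
tg=tf+\rho_A(z_t).
$$
In particular, $f$ and $g$ are infinite at the same traces. Since $K_0(A)$ is countable, $z_t=z_{t'}$ for some $t\ne t'$. Where $f$ and $g$ are finite, we get $t(g-f)=t'(g-f)$. Hence $g=f$. By symmetry, $\lambda\circ\mu=\id$ as well.
\end{proof}

\begin{lem}\label{gamma}
There is a linear homeomorphism $\gamma:\tT(B)\to\tT(A)$ such that $\lambda(f)=f\circ\gamma$ for all $f\in S(A)$. Moreover, $\phi(I(A)/A)=I(B)/B$.
\end{lem}

\begin{proof}
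For $f,g\in S(A)$, write $f\lhd g$ if $f+h=g$ for some $h\in S(A)$. Then $f\in\Aff_{++}(A)$ if and only if, for every $g\in S(A)$, there is $k$ with $f\lhd kg$. Indeed, one direction follows from (\ref{dom}), and for the other it suffices to take $g$ in $\Aff_{++}(A)$.

This condition refers only to the semigroup structure. So, by \ref{inverse}, $\lambda$ maps $\Aff_{++}(A)$ onto $\Aff_{++}(B)$. The restriction extends to a linear bijection $\Aff(A)\to\Aff(B)$. It is an order isomorphism, because $a\ge0$ if and only if $a+\Aff_{++}(A)\subset\Aff_{++}(A)$. By duality, it has the form $a\mapsto a\circ\gamma$ for a linear homeomorphism $\gamma$.

By \ref{traces} and \ref{SA}, every $f\in S(A)$ is the pointwise supremum of
$$
\{a\in\Aff_{++}(A):a\lhd f\}.
$$
The map $\lambda$ takes this set onto the corresponding set for $\lambda(f)$. Therefore $\lambda(f)=f\circ\gamma$.

Finally, let $f\in\Aff_{++}(A)$ and represent $s_A(f)$ by a projection $(P,P')$ over $C$. The entries of $P$ generate $I(A)$, those of $P'$ generate $I(B)$, and $\phi(\dot P)=\dot P'$. This proves the last statement.
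\end{proof}

\begin{thm}\label{inv}
Let $A$ and $B$ be non-unital separable simple exact $\cZ$-stable \CA s which are stably finite. Suppose that $Q(A)\cong Q(B)$. Then there are an isomorphism $(\kappa_0,\kappa_1,\gamma):\Inv(A)\to\Inv(B)$ and $z\in K_0(B)$ such that
\begin{equation}\label{scale}
\Sigma_A\circ\gamma=\Sigma_B+\rho_B(z).
\end{equation}
\end{thm}

\begin{proof}
We keep the notation above, and also write $\lambda$ for the isomorphism $a\mapsto a\circ\gamma$ from $\Aff(A)$ onto $\Aff(B)$. By \ref{gamma},
$$
C_0=q_A^{-1}(I(A))=q_B^{-1}(I(B))
$$
is an ideal of $C$ which fits into two extensions
$$
0\to B\stackrel{j_B}{\longrightarrow}C_0\stackrel{q_A}{\longrightarrow}I(A)\to0
\qquad\text{and}\qquad
0\to A\stackrel{j_A}{\longrightarrow}C_0\stackrel{q_B}{\longrightarrow}I(B)\to0 .
$$
The map $s_A$ takes $\Aff_{++}(A)$ into $V(C_0)$. So it defines a group homomorphism $s:\Aff(A)\to K_0(C_0)$. With the identification (\ref{K0I}),
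$$
(q_A)_*\circ s=\id\qquad\text{and}\qquad(q_B)_*\circ s=\lambda .
$$
Thus $(q_A)_*$ and $(q_B)_*$ are surjective on $K_0$, and they have the sections $s$ and $s\circ\lambda^{-1}$. These two sections have the same range $H$.

By \ref{K1I}, $K_1(I(A))=K_1(I(B))=0$. The two six-term exact sequences now show that $j_A$ and $j_B$ induce isomorphisms on $K_1$ and injections on $K_0$, and that
\begin{equation}\label{two}
K_0(C_0)=(j_A)_*(K_0(A))\oplus H=(j_B)_*(K_0(B))\oplus H .
\end{equation}
Put $\kappa_1=(j_B)_*^{-1}\circ(j_A)_*$ on $K_1(A)$.

For $x\in K_0(A)$, we have $(q_A)_*(j_A)_*(x)=\rho_A(x)$. Hence there is a unique $\kappa_0(x)\in K_0(B)$ such that
\begin{equation}\label{kappa}
(j_B)_*(\kappa_0(x))=s(\rho_A(x))-(j_A)_*(x).
\end{equation}
By (\ref{two}), $-\kappa_0$ is the composition of the isomorphisms $K_0(A)\cong K_0(C_0)/H\cong K_0(B)$. So $\kappa_0$ is an isomorphism. Applying $(q_B)_*$ to (\ref{kappa}), and using $q_B\circ j_A=0$, we obtain
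$$
\rho_B(\kappa_0(x))=\lambda(\rho_A(x))=\rho_A(x)\circ\gamma .
$$

Finally, $\lambda(\Sigma_A)=\Sigma_A\circ\gamma$ and $\Sigma_B$ both have image $[1]$ in $V(Q(B))$. So (\ref{scale}) follows from \ref{ess}.
\end{proof}

\section{The main theorem}

\begin{thm}\label{MT}
Let $A$ and $B$ be non-unital separable simple nuclear $\cZ$-stable \CA s which satisfy the UCT. Then $Q(A)\cong Q(B)$ if and only if one of the following holds:

{\rm (1)} $A$ and $B$ are purely infinite and $A\cong B$;

{\rm (2)} $A$ and $B$ are stably finite, and there are an isomorphism $(\kappa_0,\kappa_1,\gamma):\Inv(A)\to\Inv(B)$ and $z\in K_0(B)$ such that $\Sigma_A\circ\gamma=\Sigma_B+\rho_B(z)$.

In both cases $A\otimes\cK\cong B\otimes\cK$.
\end{thm}

\begin{proof}
Suppose that $Q(A)\cong Q(B)$. If both algebras are stably finite, then (2) holds by \ref{inv}.

Otherwise we may assume that $B$ is purely infinite. Then $B$ is stable (\cite{Zh}), so that $K_i(Q(B))\cong K_{1-i}(B)$ is countable. Also $Q(B)$ is simple (\cite{Lcs}). If $A$ were stably finite, simplicity of $Q(A)$ would give $I(A)=M(A)$. By (\ref{K0I}), $K_0(Q(A))$ would then contain the uncountable group $\Aff(A)/\rho_A(K_0(A))$, a contradiction. So $A$ is also purely infinite and stable, and $K_i(A)\cong K_i(B)$ for $i=0,1$. The Kirchberg--Phillips theorem (\cite{Ph}) gives (1).

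Conversely, (1) clearly implies that $Q(A)\cong Q(B)$. Assume (2), and put $f=\Sigma_A\circ\gamma\in\LAff(B)$. By (\ref{dom}), $k\Sigma_B-\rho_B(z)\in\LAff(B)$ for large $k$. Its sum with $f$ is $(k+1)\Sigma_B$, so $f\in S(B)$. Let $P\in M_l(M(B))$ be a projection with class $f$. The algebra $PM_l(B)P=\KK(E_f)$ is classifiable and non-unital. It has invariant $\Inv(B)$ and scale $f$. By \ref{class}, it is isomorphic to $A$. By \ref{ess}, $\dot P$ is equivalent to the unit of $Q(B)$. Therefore
$$
Q(A)\cong\dot PM_l(Q(B))\dot P\cong Q(B).
$$

For the last statement in case (2), note that stabilization leaves $\Inv$ unchanged and makes the scale infinite at every non-zero trace. So \ref{class} applies to $A\otimes\cK$ and $B\otimes\cK$.
\end{proof}

\begin{cor}\label{C1}
Let $A$ and $B$ be non-unital classifiable \CA s. Suppose that $A$ is stable, or that $A$ is stably finite and $\rho_A=0$. Then $Q(A)\cong Q(B)$ if and only if $A\cong B$.
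\end{cor}

\begin{proof}
Only case (2) of \ref{MT} needs attention. If $A$ is stable, then $\Sigma_A$ is infinite at every non-zero trace, and hence so is $\Sigma_B$. If $\rho_A=0$, then $\rho_B=0$. Either way $\Sigma_A\circ\gamma=\Sigma_B$, and \ref{class} applies.
\end{proof}

When there are projections, adding and removing them accounts for everything that the corona forgets.

\begin{cor}\label{C2}
Let $A$ and $B$ be non-unital classifiable \CA s, and suppose that $A\otimes\cK$ contains a non-zero projection. Then $Q(A)\cong Q(B)$ if and only if there are $k\ge1$ and projections $p\in M_k(A)$ and $q\in M_k(B)$ such that
$$
(1\oplus p)M_{k+1}(A)(1\oplus p)\cong(1\oplus q)M_{k+1}(B)(1\oplus q).
$$
\end{cor}

\begin{proof}
The two displayed algebras have coronas $Q(A)$ and $Q(B)$, so the condition is sufficient. In case (1) of \ref{MT}, take $p=q=0$. In case (2), let $p$ be so large a multiple of a non-zero projection over $A$ that $\rho_B(z+\kappa_0([p]))$ is strictly positive. Since $B$ is stably isomorphic to a unital simple exact $\cZ$-stable algebra, $z+\kappa_0([p])=[q]$ for a projection $q$ over $B$ (\cite{Ro}). Then
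$$
(\Sigma_A+\rho_A([p]))\circ\gamma=\Sigma_B+\rho_B([q]).
$$
Thus $\gamma$ matches the scales of the two displayed algebras, and \ref{class} applies.
\end{proof}

\begin{rem}\label{examples}
For irrational rotation algebras $A_\alpha$ and $A_\beta$, Theorem \ref{MT} shows that $Q(A_\alpha\otimes\cK)\cong Q(A_\beta\otimes\cK)$ if and only if $\Z+\beta\Z=t(\Z+\alpha\Z)$ for some $t>0$. This means that $\alpha$ and $\beta$ lie in the same $GL_2(\Z)$-orbit.

For a countable rational subspace $G\subset\R$ containing $1$, let $A_G$ be the non-unital simple AF algebra with ordered $K_0$-group $G$ and scale $1$. By \ref{IA} and \ref{K1I}, every $Q(A_G)$ is purely infinite and simple, with $K_0\cong\R$, $[1]=0$ and $K_1=0$. By Theorem \ref{MT}, however, $Q(A_G)\cong Q(A_{G'})$ if and only if $G'=tG$ for some $t>0$. So there are continuum many isomorphism classes among these coronas, in every model of ZFC.
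\end{rem}

\begin{rem}
Theorem \ref{MT} decides when an isomorphism of coronas exists. It does not assert that a given isomorphism comes from the underlying algebras. Nuclearity and the UCT enter only through the classification theorems, but exactness and $\cZ$-stability are used in the proof of \ref{inv}. We do not know whether isomorphic coronas force stable isomorphism for arbitrary separable simple \CA s.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{Br} L. G. Brown, \emph{Determination of $A$ from $M(A)$ and related matters}, C. R. Math. Rep. Acad. Sci. Canada 10 (1988).

\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Classifying $^*$-homomorphisms I: Unital simple nuclear $C^*$-algebras}, arXiv:2307.06480.

\bibitem{CE} J. Castillejos and S. Evington, \emph{Nuclear dimension of simple stably projectionless $C^*$-algebras}, Anal. PDE 13 (2020).

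\bibitem{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter, \emph{Nuclear dimension of simple $C^*$-algebras}, Invent. Math. 224 (2021).

\bibitem{CEI} K. Coward, G. A. Elliott and C. Ivanescu, \emph{The Cuntz semigroup as an invariant for $C^*$-algebras}, J. Reine Angew. Math. 623 (2008).

\bibitem{Cu} J. Cuntz, \emph{$K$-theory for certain $C^*$-algebras}, Ann. of Math. 113 (1981).

\bibitem{El} G. A. Elliott, \emph{Derivations of matroid $C^*$-algebras, II}, Ann. of Math. 100 (1974).

\bibitem{EGLN} G. A. Elliott, G. Gong, H. Lin and Z. Niu, \emph{On the classification of simple amenable $C^*$-algebras with finite decomposition rank, II}, J. Noncommut. Geom.; arXiv:1507.03437.

\bibitem{ERS} G. A. Elliott, L. Robert and L. Santiago, \emph{The cone of lower semicontinuous traces on a $C^*$-algebra}, Amer. J. Math. 133 (2011).

\bibitem{Fa} I. Farah, \emph{The Calkin algebra, Kazhdan's property (T), and strongly self-absorbing $C^*$-algebras}, arXiv:2208.12301.

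\bibitem{FGVV} I. Farah, S. Ghasemi, A. Vaccaro and A. Vignati, \emph{Corona rigidity}, arXiv:2201.11618.

\bibitem{FS} I. Farah and G. Szab\'o, \emph{Coronas and strongly self-absorbing $C^*$-algebras}, arXiv:2411.02274.

\bibitem{FLL} X. Fu, K. Li and H. Lin, \emph{Tracial approximate divisibility and stable rank one}, J. London Math. Soc. 106 (2022).

\bibitem{Gh} S. Ghasemi, \emph{Reduced products of metric structures: a metric Feferman--Vaught theorem}, J. Symbolic Logic 81 (2016).

\bibitem{GL} G. Gong and H. Lin, \emph{On classification of non-unital amenable simple $C^*$-algebras, III}, Ann. K-Theory 7 (2022), and its sequel on stably projectionless $C^*$-algebras, arXiv:2112.14003.

\bibitem{GLN} G. Gong, H. Lin and Z. Niu, \emph{A classification of finite simple amenable $\cZ$-stable $C^*$-algebras, I and II}, C. R. Math. Acad. Sci. Soc. R. Can. 42 (2020).

\bibitem{Ha} U. Haagerup, \emph{Injectivity and decomposition of completely bounded maps}, Lecture Notes in Math. 1132, Springer, 1985.

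\bibitem{HLS} N. Higson, V. Lafforgue and G. Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. 12 (2002).

\bibitem{Ji} X. Jiang, \emph{Nonstable $K$-theory for $\cZ$-stable $C^*$-algebras}, arXiv:math/9707228.

\bibitem{KNZ} V. Kaftal, P. W. Ng and S. Zhang, \emph{The minimal ideal in multiplier algebras}, J. Operator Theory 79 (2018).

\bibitem{Lcs} H. Lin, \emph{Simple $C^*$-algebras with continuous scales and simple corona algebras}, Proc. Amer. Math. Soc. 112 (1991).

\bibitem{Lin} H. Lin, \emph{Homotopy of unitaries in simple $C^*$-algebras with tracial rank one}, J. Funct. Anal. 258 (2010).

\bibitem{LN} H. Lin and P. W. Ng, \emph{The corona algebra of the stabilized Jiang--Su algebra}, J. Funct. Anal. 270 (2016).

\bibitem{MT} V. Manuilov and K. Thomsen, \emph{On the lack of inverses to $C^*$-extensions related to property T groups}, Canad. Math. Bull. 50 (2007).

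\bibitem{Ph} N. C. Phillips, \emph{A classification theorem for nuclear purely infinite simple $C^*$-algebras}, Doc. Math. 5 (2000).

\bibitem{Ro} M. R{\o}rdam, \emph{The stable and the real rank of $\cZ$-absorbing $C^*$-algebras}, Internat. J. Math. 15 (2004).

\bibitem{Sa} S. Sakai, \emph{Derivations of simple $C^*$-algebras, III}, T\^ohoku Math. J. 23 (1971).

\bibitem{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. 185 (2017).

\bibitem{Vi} A. Vignati, \emph{Rigidity conjectures for continuous quotients}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{Wa} S. Wassermann, \emph{$C^*$-algebras associated with groups with Kazhdan's property T}, Ann. of Math. 134 (1991).

\bibitem{Zh} S. Zhang, \emph{Certain $C^*$-algebras with real rank zero and their corona and multiplier algebras, I}, Pacific J. Math. 155 (1992).

\end{thebibliography}

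\end{document}
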